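\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ds}{D_{\mathrm s}}
\newcommand{\Do}{D_{\mathrm o}}
\newcommand{\dd}{\mathrm d}
\newcommand{\jj}{\mathsf j}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\sn}[1]{\big[\!\!\big[\,#1\,\big]\!\!\big]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
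\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Mean field games with hard-core exclusion]{The convergence problem for mean field games with hard-core exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the limit of the closed-loop Nash equilibria of a game whose players cannot overlap. The players fill a positive fraction of a lattice torus of dimension $d\ge2$, at most one to a site, and each controls her own jump rates. For short horizons, or for small costs on any fixed horizon, we prove that the values, the density and the trajectory of a typical player converge as the mesh tends to zero. No monotonicity is assumed and the interaction is not smoothed. The limit is a forward-backward system with a local, non-separable Hamiltonian, determined by a cell problem. It differs from the usual congestion models: its mobility is governed by the self-diffusion coefficient of the exclusion process, and it contains an interaction through the controls.
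\end{abstract}

\maketitle

\section{Introduction}

Mean field games were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe Nash equilibria of games with many players. Showing that the equilibria do converge to the proposed limit is known as the \emph{convergence problem}. For closed-loop equilibria with monotone, regularizing couplings, it was solved in \cite{CDLL} by means of the master equation. Other approaches use compactness \cite{Lac} or backward stochastic equations \cite{PT}. For master equations with non-separable nonlocal Hamiltonians we refer to \cite{GMMZ,JM}.

Many applications call for Hamiltonians that are both non-separable and \emph{local}. In a crowd, for instance, the cost of moving depends on the density at the position of the player \cite{AP,BDMW,GM}. Building on \cite{Amb}, Ambrose and M\'esz\'aros \cite{AM} solved the master equation for such Hamiltonians in short time without monotonicity, and they pointed to the convergence problem as a further goal. The closest result on that problem is due to Cardaliaguet \cite{Car}. It concerns a separable, strictly monotone local coupling, which in the main example is smoothed at a scale $(\log N)^{-\beta}$. Games with moderate interactions are studied in \cite{FGL,KOS,Dje}.

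In these works each player interacts with a diverging number of others, and the macroscopic coupling is written into the $N$-player game from the start, through a smoothed density. In an actual crowd congestion has a more basic cause: two people cannot be in the same place. Each player then interacts strongly with a few neighbours, and the form of the limit is itself part of the question.

\medskip

In this paper we answer this question for the standard microscopic model of volume exclusion. We place $N\asymp n^d$ players on a lattice torus of mesh $1/n$. A player can only jump to a vacant neighbouring site. She may change her jump rates from the reference value $n^2$ at an entropic cost. She also pays a running cost $f$, which depends on the nearby sites, and a final cost $g$. We show that the Nash system converges to
\begin{equation}\label{eq:mfg}
\left\{
\begin{array}{l}
\displaystyle-\partial_tu-\nabla\cdot\big(\Ds(m)\nabla u\big)+\frac{1-\Ds(m)}{m}\,\nabla m\cdot\nabla u+\big(2\Ds(m)-\Do(m)\big)|\nabla u|^2=F(x,m),\\[8pt]
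\partial_tm-\Delta m-2\,\nabla\cdot\big(m\Ds(m)\nabla u\big)=0,\\[5pt]
m(0,\cdot)=m_0,\qquad u(T,\cdot)=g.
\end{array}\right.
\end{equation}
Here $m$ is the occupied fraction of space, $F$ is the Bernoulli average of $f$, and $\Ds$ is the self-diffusion coefficient of the symmetric exclusion process \cite{KV,Spo}. The coefficient $\Do$ is the part of the variational energy defining $\Ds$ that is carried by the player's \emph{own} jumps. For $0<m<1$,
\[
0<\Do(m)<\Ds(m)<1-m .
\]
To our knowledge, this is the first hydrodynamic limit for Nash equilibria with hard-core interaction at positive volume fraction.

The strict inequalities have two consequences. First, the mobility in \eqref{eq:mfg} is $m\Ds(m)$. It is smaller than the mobility $m(1-m)$, which describes the response of the exclusion process to a common force \cite{KOV} and is a usual choice in crowd models \cite{BDMW}. Second, the velocity $-2\Ds\nabla u$ is not obtained by differentiating $(2\Ds-\Do)|p|^2$, so \eqref{eq:mfg} is not a mean field game of the standard form. It is a mean field game of controls, with Hamiltonian
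\[
\mathcal H=\Do(m)|p|^2+\Big(2\big(\Ds(m)-\Do(m)\big)\nabla u+\frac{1-\Ds(m)}m\nabla m\Big)\cdot p-F(x,m),
\]
evaluated and differentiated at $p=\nabla u$. Thus a player moves by her own effort with mobility $\Do$, and she is also carried along by the efforts of the others. A loss of the standard structure has been observed before in periodic homogenization \cite{CDM,LS}.

\medskip

The main difficulty is that the value of a player depends on the position of each neighbour as strongly as on her own. Functions of the form $U(t,x_i,\text{empirical measure})$ with $U$ smooth, on which \cite{CDLL,Car} rely, therefore miss the equilibrium strategies at leading order. We add a microscopic corrector, in the spirit of the perturbed test function method \cite{Eva}, and compare the result with the true value along the equilibrium dynamics. Comparisons along the equilibrium are used in \cite{CDLL,PT}. The new ingredient that closes ours is a Bessel inequality for the correctors of different players, with a constant that does not deteriorate as the correctors are refined.

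We also borrow several tools from the theory of hydrodynamic limits. These are entropy and superexponential estimates \cite{GPV,KOV}, the non-gradient method and the colouring of particles \cite{Var,Qua,QRV}, forward-backward martingales \cite{LZ}, and weighted estimates in the polynomial degree \cite{LOV}. When $f=g=0$, nobody exerts any control and we recover the known tagged particle diffusion of \cite{Qua,Rez}.

The result has limitations. It concerns this particular game rather than the general Hamiltonians of \cite{AM}. Like \cite{AM}, it replaces monotonicity by a smallness condition. It gives no rate of convergence.

\medskip

The paper is organized as follows. Section \ref{sec:prelim} contains the assumptions, the main theorem and the plan of its proof. Sections \ref{sec:cell}, \ref{sec:local} and \ref{sec:test} carry out the three steps of this plan, and Section \ref{sec:conv} concludes. Appendix \ref{app} solves \eqref{eq:mfg}.

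\section{Preliminaries, assumptions and the main theorem}\label{sec:prelim}

Let $\T^d=\R^d/\Z^d$ and $\T_n=(n^{-1}\Z/\Z)^d$. The letter $e$ runs over the $2d$ unit vectors of $\Z^d$. Put $\Z^d_*=\Z^d\setminus\{0\}$ and $\cX=\{0,1\}^{\Z^d_*}$. Let $E_\rho$ be the expectation under the Bernoulli product measure $\nu_\rho$ on $\cX$. A function $\phi$ on $\cX$ is \emph{local} if it depends on finitely many coordinates. In that case $\bar\phi(\rho):=E_\rho\phi$ is a polynomial.

Let $N=N_n$, and let $\Omega_n$ be the set of configurations $\x=(x_1,\dots,x_N)$ of distinct points of $\T_n$. We set $\eta(y)=1$ if the site $y$ is occupied and $\eta(y)=0$ otherwise. The environment $\tau_i\eta\in\cX$ of player $i$ and the empirical measure are
\[
\tau_i\eta(z)=\eta(x_i+z/n),\qquad \pi^n=n^{-d}\sum_i\delta_{x_i}.
\]

\medskip
\noindent{\bf Standing assumptions.} We assume that
\begin{gather}
d\ge2,\qquad m_0\in C^3(\T^d),\qquad 0<m_0<1,\tag{H1}\label{H1}\\
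g\in C^3(\T^d),\qquad f(x,\eta)\text{ is $C^1$ in $x\in\T^d$ and depends on finitely many coordinates of $\eta\in\cX$}.\tag{H2}\label{H2}
\end{gather}
The initial configurations $\x^n\in\Omega_n$ are deterministic, and we only require that
\begin{equation}
n^{-d}\textstyle\sum_i\delta_{x^n_i}\rightharpoonup m_0(x)\,dx.\tag{H3}\label{H3}
\end{equation}
We write $f^i=f(x_i,\tau_i\eta)$ and $F(x,\rho)=E_\rho f(x,\cdot)$. The size of the costs is
\[
\Lambda:=\|g\|_{C^3}+\|f\|_\infty+\|F\|_{C^1(\T^d\times[0,1])}.
\]
For example, $f$ may be a potential plus any function of the number of occupied neighbouring sites. Attraction is allowed as well as aversion.

\subsection{The $N$-player game}
A \emph{move} at $\x$ is a pair $(j,e)$ such that $x_j+e/n$ is vacant, and $\x^{j,e}$ is the resulting configuration. A \emph{field} $Y$ assigns a number $Y_{j,e}(\x)$ to each move. It is \emph{antisymmetric} if $Y_{j,-e}(\x^{j,e})=-Y_{j,e}(\x)$. Sums over $(j,e)$ always run over the available moves. We write $Y\cdot Y'=\sum_{j,e}Y_{j,e}Y'_{j,e}$ and $|Y|^2=Y\cdot Y$, and $Y_i$ is the part of $Y$ carried by the moves of player $i$. For a function $V$ on $\Omega_n$, set
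\[
\nabla^n_{j,e}V=n\big(V(\x^{j,e})-V(\x)\big),\qquad \dv^nY=n\sum_{j,e}Y_{j,e}.
\]

Player $j$ chooses bounded feedbacks $\lambda_{j,e}(t,\x)\ge0$, and the move $(j,e)$ occurs at rate $n^2\lambda_{j,e}$. With $a=n(\lambda-1)$, the configuration $X_t$ has generator
\[
L_aV=\dv^n\nabla^nV+a\cdot\nabla^nV .
\]
Player $i$ minimizes
\[
\E\Big[\int_0^T(\cL^i+f^i)\,dt+g(X^i_T)\Big],\qquad \cL^i=n^2\sum_e\ell(\lambda_{i,e}),\qquad \ell(\lambda)=\lambda\log\lambda-\lambda+1.
\]
Here $\cL^i$ is the relative entropy rate of her jumps, the lattice version of the quadratic cost $\frac12|a_i|^2$. The Nash system is
\begin{equation}\label{eq:nash}
-\partial_tv^i=L_av^i+\cL^i+f^i,\qquad \lambda_{j,e}=\exp\big(-n^{-1}\nabla^n_{j,e}v^j\big),\qquad v^i(T,\x)=g(x_i).
\end{equation}
It has a unique solution by Lemma \ref{lem:apriori} below. Since $\lambda_i$ minimizes the right-hand side of the $i$-th equation, these feedbacks form a closed-loop Nash equilibrium. From now on $a$, $\lambda$ and $X$ refer to this equilibrium.

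\subsection{The effective coefficients}
Let $s_e$ be the bijection of $\Z^d_*$ given by $s_e(z)=z+e$ for $z\ne-e$, and $s_e(-e)=e$. Its inverse is $s_{-e}$. For a function $\chi$ on $\cX$ and an unoriented bond $b$ of $\Z^d_*$, define
\[
S_e\chi(\eta)=\chi(\eta\circ s_e),\qquad S_b\chi(\eta)=\chi(\eta^b),\qquad P_e\chi=(1-\eta(e))\chi,
\]
where $\eta^b$ is $\eta$ with the values at the ends of $b$ exchanged. Note that $S_eP_{-e}=P_eS_e$.

A \emph{flow} is a collection $\xi=((\xi_e)_e,(\xi_b)_b)$ of functions on $\cX$ such that
\[
P_e\xi_e=\xi_e,\qquad S_e\xi_{-e}=-\xi_e,\qquad S_b\xi_b=-\xi_b .
\]
We call $(\xi_e)$ its \emph{own part} and $(\xi_b)$ its \emph{environment part}. The flow is local if its components are local and only finitely many are nonzero. Set
\[
\|\xi\|_\rho^2=\sum_eE_\rho\xi_e^2+\sum_bE_\rho\xi_b^2,\qquad \dv\xi=\sum_e\xi_e+\sum_b\xi_b,\qquad \jj(\xi)=\frac12\sum_e\xi_e\,e .
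\]
The gradient of a local function $\chi$ and the displacement flow in a direction $p\in\R^d$ are
\[
\dd\chi=\big((P_e(S_e-1)\chi)_e,\ ((S_b-1)\chi)_b\big),\qquad \iota_p=\big(((p\cdot e)P_e1)_e,\ 0\big).
\]
For local $\xi$ we have $\langle\xi,\dd\chi\rangle_\rho=-2E_\rho[\chi\dv\xi]$.

\begin{definition}
For $0<\rho<1$, let $\omega_p=\omega_p^\rho$ be the orthogonal projection of $\iota_p$ onto the square integrable flows that are orthogonal to all $\dd\chi$. We define
\[
2\Ds(\rho)|p|^2=\|\omega_p\|_\rho^2=\inf_{\chi\text{ local}}\|\iota_p+\dd\chi\|^2_\rho,\qquad 2\Do(\rho)|p|^2=\sum_eE_\rho\big[(\omega_p)_e^2\big].
\]
\end{definition}

Both quadratic forms are multiples of $|p|^2$ by lattice symmetry. Since $\langle\xi,\iota_{p'}\rangle_\rho=2p'\cdot E_\rho\jj(\xi)$, we have
\begin{equation}\label{eq:mean}
E_\rho\,\jj(\omega_p)=\Ds(\rho)p .
\end{equation}
The infimum is the variational formula for the self-diffusion coefficient \cite{Spo}. We use one known fact about it.

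\begin{theorem}[Landim, Olla and Varadhan \cite{LOV}]\label{thm:LOV}
The function $\Ds$ extends to an element of $C^\infty([0,1])$.
\end{theorem}

We shall see that $\Ds(0)=1$, so $\Xi(\rho):=\Ds'(\rho)-(1-\Ds(\rho))/\rho$ is also smooth on $[0,1]$. Given a solution $(u,m)$ of \eqref{eq:mfg} and a density $\mu$, put
\[
\cA[\mu]\varphi=\Ds(\mu)\Delta\varphi+\Xi(\mu)\nabla\mu\cdot\nabla\varphi-2\Ds(\mu)\nabla u\cdot\nabla\varphi,\qquad \cA=\cA[m].
\]
Then \eqref{eq:mfg} reads
\begin{equation}\label{eq:short}
(\partial_t+\cA)u+\Do(m)|\nabla u|^2+F(x,m)=0,\qquad \partial_tm=\cA^*m .
\end{equation}

We can now state the main result.

\begin{theorem}\label{thm:main}
Assume \eqref{H1}--\eqref{H2} and let $R>0$. There is $c_*=c_*(d,m_0,R)>0$ with the following property. If $T,\Lambda\le R$ and $T\Lambda\le c_*$, then \eqref{eq:mfg} has a classical solution $(u,m)$, with $0<m<1$, to which the equilibrium started from any sequence $\x^n$ satisfying \eqref{H3} converges in the following sense.
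\begin{itemize}
\item[(i)] The values converge:
\[
\lim_{n\to\infty}\frac1N\sum_{i=1}^N\big|v^i(0,\x^n)-u(0,x^n_i)\big|^2=0 .
\]
\item[(ii)] For every $\psi\in C(\T^d)$, $\sup_{t\le T}|\langle\pi^n_t-m(t),\psi\rangle|\to0$ in probability.
\item[(iii)] The trajectory of a player chosen uniformly at random converges in law to the diffusion with generator $\cA$ and initial density $m_0/\int m_0$.
\end{itemize}
\end{theorem}

\begin{remark}
Starting the game at a time $t_0$, part (i) says that the solution of the Nash system converges to the master function $U(t_0,x,m_0):=u(t_0,x)$ of \eqref{eq:mfg}. No differentiability of $U$ in the measure is needed. The proof also identifies the strategies. In the mean square sense given by $\cE=0$ in \eqref{eq:ED}, $a_{i,e}$ is approximated by local versions of $-(\omega^{m}_{\nabla u})_e(\tau_i\eta)$.
\end{remark}

\subsection{The plan of the proof}
Throughout, $C$ denotes constants that depend only on $d$, $m_0$ and $R$. The following proposition is proved in Appendix \ref{app}.

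\begin{proposition}\label{prop:mfg}
If $c_*$ is small enough, then \eqref{eq:mfg} has a classical solution satisfying
\begin{equation}\label{eq:bounds}
\|u\|_{C^{1,2}}\le C\Lambda,\qquad \|m\|_{C^{1,2}}\le C,\qquad C^{-1}\le m\le1-C^{-1}.
\end{equation}
\end{proposition}

We fix such a solution and proceed in three steps.

\medskip
{\bf Step 1.} In Section \ref{sec:cell} we approximate $\omega_p$, with an accuracy set by a parameter $\delta$, both by flows $\iota_p+\dd\chi$ and by local divergence-free flows $\xi$. The first approximation gives the corrector. The second removes the terms of order $n$ from the generator.

\medskip
{\bf Step 2.} In Section \ref{sec:local} we prove local equilibrium estimates along the Nash dynamics, at a spatial scale $\e$. They use only an entropy bound. They are uniform over weights attached to the players, so by duality they control each player's time integrals before these are summed.

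\medskip
{\bf Step 3.} In Section \ref{sec:test} we construct corrected test functions $w^i$ and a candidate $-q$ for the equilibrium control. We bound the error in the equation for $w^i$ by $T$ times the errors in the control and in the density.

\medskip
In Section \ref{sec:conv} an exact identity for the entropic cost bounds the error in the control by the error in the equation. This closes the estimate when $T\Lambda^2$ is small.

The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with $\delta$ and $\e$ fixed. They are uniform in time, in the configuration and in the players. We write
\[
\Lim:=\limsup_{\delta\to0}\,\limsup_{\e\to0}\,\limsup_{n\to\infty}.
\]
Functions on $\Omega_n$ that appear in time integrals are evaluated at $X_t$.

\subsection{Some preliminary estimates}
The solution of \eqref{eq:nash} is equivariant under relabelling, by uniqueness. We may therefore distribute the labels uniformly at random over the sites of $\x^n$, which does not affect Theorem \ref{thm:main}. Let $\PP$ be the resulting law of $X$. Let $\PP_{\rm eq}$ be the law of the uncontrolled process started from the uniform measure on $\Omega_n$. It is stationary and reversible.

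\begin{lemma}\label{lem:apriori}
The system \eqref{eq:nash} has a unique solution. It satisfies $|v^i|\le C$ and $C^{-1}\le\lambda_{j,e}\le C$. For every stopping time $\theta\le T$,
\begin{equation}\label{eq:entropy}
\E\Big[\int_\theta^T|a_i|^2dt\,\Big|\,\mathcal F_\theta\Big]\le C,\qquad\text{and}\qquad H(\PP\,|\,\PP_{\rm eq})\le Cn^d .
\end{equation}
\end{lemma}

\begin{proof}
The system is an ordinary differential equation with smooth right-hand side. On its interval of existence, $v^i$ is the optimal cost of player $i$ against the other feedbacks. Since $\cL^i\ge0$ and the choice $\lambda_i=1$ is free, $|v^i|\le(1+T)\Lambda$. This gives global existence and the bounds on $\lambda$, so that $|a_i|^2\le C\cL^i$. Dynkin's formula for $v^i$ gives $\E[\int_\theta^T\cL^idt\,|\,\mathcal F_\theta]\le C$. Finally, the relative entropy equals $\log\binom{n^d}N+\sum_i\E\int_0^T\cL^idt$.
\end{proof}

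To a field $Y$ we associate the current $J[Y]=n^{-d}\sum_{j,e}Y_{j,e}\,e\,\delta_{X^j_t}\,dt$. For any smooth vector field $\psi$, Young's inequality gives
\begin{equation}\label{eq:young}
\langle J[Y],\psi\rangle-n^{-d}\int_0^T\sum_{y\in\T_n}|\psi(t,y)|^2dt\le Cn^{-d}\int_0^T|Y|^2dt .
\end{equation}

\begin{lemma}\label{lem:tight}
Every subsequence has a further subsequence along which $(\pi^n,J[a])$ converges in law to a pair $(\mu,J)$. The path $\mu$ is weakly continuous, $0\le\mu\le1$, and
\begin{equation}\label{eq:mu}
\partial_t\mu=\Delta\mu-\nabla\cdot J,\qquad\mu(0)=m_0,\qquad \E\|J\|^2_{L^2_{t,x}}+\E\|\mu\|_{L^2_tH^1_x}^2\le C .
\end{equation}
\end{lemma}

\begin{proof}
Blocked jumps cancel in pairs when the uncontrolled generator acts on $\langle\pi^n,\psi\rangle$. Hence, for smooth $\psi$,
\[
L_a\langle\pi^n,\psi\rangle=\langle\pi^n,\Delta\psi\rangle+n^{-d}\sum_{j,e}a_{j,e}\big(e\cdot\nabla\psi(x_j)+O(1/n)\big)+O(1/n).
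\]
This is bounded in $L^2(\PP\otimes dt)$, and the Dynkin martingale has variance $O(n^{-d})$. So $\pi^n$ is tight in the Skorokhod space, with continuous limits. The currents have bounded expected mass, so they are tight in a negative Sobolev space. The equation passes to the limit, and exclusion gives $\mu\le1$.

In \eqref{eq:young} with $Y=a$, take the maximum over a finite set of $\psi$ containing $0$ and apply Fatou's lemma. Letting the set increase to a dense one yields $\E\|J\|_{L^2}^2\le C$. The bound on $\mu$ is the energy estimate for the heat equation.
\end{proof}

It suffices to prove Theorem \ref{thm:main} along such a subsequence, which we now fix.

\section{Analysis of the cell problem}\label{sec:cell}

The functions $\prod_{z\in A}(\eta(z)-\rho)/\sqrt{\rho(1-\rho)}$, for finite $A\subset\Z^d_*$, form an orthonormal basis of $L^2(\nu_\rho)$. We use it to identify all these spaces with the $\ell^2$ space over finite sets. Local functions correspond to finitely supported ones. We write $h^{(k)}$ for the part of $h$ of degree $k$, that is, carried by the sets with $k$ elements.

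In this representation $S_e$ and $S_b$ preserve the degree and do not depend on $\rho$. Indeed, $S_e\chi(A)=\chi(s_{-e}A)$ and $S_b\chi(A)=\chi(A^b)$. The projection $P_e=P^\rho_e$ acts on each pair $A$, $A\cup\{e\}$, with $e\notin A$, by the matrix
\begin{equation}\label{eq:P}
\begin{pmatrix}1-\rho&-\sqrt{\rho(1-\rho)}\\-\sqrt{\rho(1-\rho)}&\rho\end{pmatrix}.
\end{equation}
Let $\mathcal G_k$ be the graph whose vertices are the $k$-element sets and whose edges join $A$ to $A^b\ne A$. An environment flow, meaning a flow with no own part, is in each degree $k$ an antisymmetric function on the oriented edges of $\mathcal G_k$. We write $\dd_*\chi=((S_b-1)\chi)_b$ for the gradient on these graphs.

\begin{lemma}\label{lem:route}
\begin{itemize}
\item[(a)] There are degree-preserving linear maps $I_e$ from environment flows to functions, independent of $\rho$, such that
\[
I_e\dd_*\chi=(S_e-1)\chi,\qquad \|I_e\gamma^{(k)}\|\le C\sqrt k\,\|\gamma^{(k)}\|.
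\]
Their adjoints $I_e^*$ map local functions to local flows.
\item[(b)] A square integrable environment flow orthogonal to all $\dd_*\chi$ is a limit of local divergence-free environment flows.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We join $A$ to $s_{-e}A$ by a path in $\mathcal G_k$. Move the points $z\in A$ to $s_{-e}z$ one at a time, in order of increasing $z\cdot e$, breaking ties lexicographically. Each target is free when it is needed. Every step is an edge, except the step from $e$ to $-e$. For that step we use a fixed sequence of bond exchanges whose product is the transposition of $e$ and $-e$. Such a sequence exists because $d\ge2$.

The path has at most $k+C$ edges. The current set and the point being moved (with the stage reached, in the exceptional step) determine $A$. Hence each edge is used at most $C$ times by all the paths together. Let $I_e\gamma(A)$ be the sum of $\gamma$ along the path. The bound follows from the Cauchy--Schwarz inequality, and the other claims are immediate.

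(b) We may fix the degree $k$. Let $\gamma$ be orthogonal to all $\dd_*\chi$ and to all local divergence-free flows. We must show that $\gamma=0$. Its sum around each cycle vanishes, so $\gamma=\dd_*h$ for some function $h$ on $\mathcal G_k$.

View $h$ as a symmetric function on the $k$-tuples of distinct nonzero sites, and extend it to $\Z^{dk}$ by its value at a nearest such tuple. That tuple is at bounded distance. Moreover, sets at bounded distance are joined in $\mathcal G_k$ by paths of bounded length, with bounds depending on $k$. The extension therefore has a square summable gradient. By the Fourier transform, such a gradient on $\Z^{dk}$ is an $\ell^2$ limit of gradients of finitely supported functions. Restricting and symmetrizing, we see that $\gamma$ is a limit of flows $\dd_*\chi$. Thus $\gamma=0$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $|p|=1$, let $\gamma$ be the environment part of $\omega=\omega_p^\rho$, and put $G_e=p\cdot e+I_e\gamma$. Then $\omega_e=P_eG_e$. For every $j\ge0$ we have $\sum_kk^j\|\gamma^{(k)}\|^2\le C_j$, uniformly in $\rho$.
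\end{lemma}

\begin{proof}
Let $\mathcal K$ be the closure of $\{\dd_*\chi\}$. It does not depend on $\rho$, and it is stable under projection onto each degree. Since $\omega-\iota_p$ is a limit of gradients, $\gamma\in\mathcal K$. Passing to the limit degree by degree, with Lemma \ref{lem:route}(a) and \eqref{eq:P}, gives $\omega_e=P_eG_e$. In the same way, the orthogonality of $\omega$ to gradients gives
\begin{equation}\label{eq:EL}
\sum_e\langle P_eG_e,I_e\gamma'\rangle+\langle\gamma,\gamma'\rangle=0\qquad\text{for all }\gamma'\in\mathcal K\text{ with }\sum_kk\|\gamma'^{(k)}\|^2<\infty .
\end{equation}
Let $W$ be a finitely supported function of the degree with $W(0)=1$, and take $\gamma'=W^2\gamma$. We obtain
\[
\sum_e\langle P_eG_e,W^2G_e\rangle+\|W\gamma\|^2=\langle\omega,\iota_p\rangle\le2 .
\]
Since $P_e$ is a symmetric projection that changes the degree by at most one,
\[
\langle P_eG_e,W^2G_e\rangle=\|P_eWG_e\|^2+\sum_k\big(W(k+1)-W(k)\big)^2\langle P_eG_e^{(k)},G_e^{(k+1)}\rangle .
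\]
By Lemma \ref{lem:route}(a), it follows that
\[
\|W\gamma\|^2\le2+C\sum_k(k+1)\big(W(k+1)-W(k)\big)^2\big(\one_{k=0}+\|\gamma^{(k)}\|^2+\|\gamma^{(k+1)}\|^2\big).
\]
Choose $W(k)=(1+k)^{j/2}\min\{1,(2-k/L)_+\}$. Then $(k+1)(W(k+1)-W(k))^2\le C_j(1+k)^{j-1}$, uniformly in $L\ge1$. Let $L\to\infty$ and argue by induction on $j$, starting from $\|\gamma\|^2\le2$.
\end{proof}

If $\beta$ is a flow with no environment part, we define its \emph{completion} by
\[
\hat\beta=\Big((\beta_e)_e,\ -\sum_eI_e^*\beta_e\Big).
\]
By Lemma \ref{lem:route}(a), $\|\hat\beta\|^2\le C\sum_{e,k}(1+k)\|\beta_e^{(k)}\|^2$, and $\hat\beta$ is orthogonal to all gradients. If $\beta$ is local, then $\hat\beta$ is local and $\dv\hat\beta=0$ identically on $\cX$. As a flow on $\cX$, it is then orthogonal to gradients at every density. We denote by $\xi^0_p$ the completion of $\iota_p$ computed at $\rho=1/2$.

\begin{proposition}\label{prop:coef}
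The function $\Do$ is locally Lipschitz on $(0,1)$, and
\begin{equation}\label{eq:coef}
0<\frac{\Ds(\rho)^2}{1-\rho}\le\Do(\rho)<\Ds(\rho)<1-\rho,\qquad \|\iota_p-\omega_p\|^2_\rho\le C\rho(1-\rho)|p|^2 .
\end{equation}
In particular, $\Ds$ and $\Do$ extend continuously with the value $1$ at $\rho=0$ and the value $0$ at $\rho=1$.
\end{proposition}

\begin{proof}
Let $|p|=1$. We mark with a tilde the objects associated with a second density $\tilde\rho$. Subtracting the two relations \eqref{eq:EL} with $\gamma'=\gamma-\tilde\gamma$, we get
\[
\sum_e\|P_eI_e\gamma'\|^2+\|\gamma'\|^2=\sum_e\langle I_e^*(\tilde P_e-P_e)\tilde G_e,\gamma'\rangle\le C\max_e\|\tilde P_e-P_e\|\,\|\gamma'\|,
\]
where we used Lemma \ref{lem:moments} with $j=2$. Hence $\|P_eG_e-\tilde P_e\tilde G_e\|\le C\max_e\|\tilde P_e-P_e\|$, and $\Do$ is locally Lipschitz by \eqref{eq:P}.

Since $\langle\omega_p,\xi^0_p\rangle=\langle\iota_p,\xi^0_p\rangle=2(1-\rho)$, we have $\Ds>0$. The Cauchy--Schwarz inequality applied to $2\Ds=\langle\omega_p,\iota_p\rangle$ gives $\Ds^2\le(1-\rho)\Do$. If $\gamma$ vanished, Lemma \ref{lem:moments} would give $\omega_p=\iota_p$. This is impossible, because $\dv\iota_p=-\sum_e(p\cdot e)\eta(e)\neq0$. Hence $\Do<\Ds<1-\rho$. Finally,
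\[
\langle\iota_p,\dd\chi\rangle=-\sqrt{\rho(1-\rho)}\sum_e(p\cdot e)(I_e\dd_*\chi)(\{e\})\le C\sqrt{\rho(1-\rho)}\,\|\dd\chi\|,
\]
which bounds the projection of $\iota_p$ onto the gradients.
\end{proof}

A \emph{local family} is a finite sum $\beta(\rho,p)=\sum_k(c_k(\rho)\cdot p)\beta_k$, where $c_k\in C^\infty(\R;\R^d)$ and the $\beta_k$ are all local flows or all local functions. It is \emph{interior} if the $c_k$ have compact support in $(0,1)$. For $0<\delta<1/4$ we fix a smooth cutoff $\vartheta$ with $\one_{[2\delta,1-2\delta]}\le\vartheta\le\one_{[\delta,1-\delta]}$ and $|\vartheta'|\le C/\delta$.

\begin{proposition}\label{prop:corr}
For each $\delta$ there are interior families $\chi$ of functions and $\xi=\sum_k(c_k(\rho)\cdot p)\xi_k$ of flows, with $\dv\xi_k=0$, such that for all $\rho\in(0,1)$ and $p\in\R^d$,
\begin{align}
\|\vartheta(\rho)\iota_p+\dd\chi(\rho,p)-\xi(\rho,p)\|_\rho&\le\delta|p|,\label{eq:c1}\\
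\|\iota_p+\dd\chi(\rho,p)-\omega_p\|_\rho&\le C\sqrt\delta\,|p|,\label{eq:c2}\\
E_\rho\,\jj(\xi(\rho,p))&=\vartheta(\rho)\Ds(\rho)p.\label{eq:c3}
\end{align}
\end{proposition}

\begin{proof}
Fix $\rho$ and $p$, and let $\beta$ be the own part of $\omega_p$. By Lemma \ref{lem:moments}, $\hat\beta$ is square integrable. If the $h_e$ are finitely supported truncations of the $\beta_e$, then $\frac12P_e(h_e-S_eh_{-e})$ defines a local flow, whose completion tends to $\hat\beta$ as the truncation is removed. The difference $\omega_p-\hat\beta$ is covered by Lemma \ref{lem:route}(b). Thus $\omega_p$ is a limit of local divergence-free flows.

Given $\delta'>0$, we can therefore find local $\chi$ and $\xi$ with $\dv\xi=0$ and $\|\iota_p+\dd\chi-\xi\|_\rho<\delta'$. This inequality persists for nearby densities. Apply it to the coordinate directions, extend linearly in $p$, and take a partition of unity on $[\delta,1-\delta]$. We obtain families with $\|\iota_p+\dd\chi-\xi\|_\rho\le C\delta'|p|$ on this interval. By orthogonality,
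\[
\|\iota_p+\dd\chi-\xi\|_\rho^2=\|\iota_p+\dd\chi-\omega_p\|_\rho^2+\|\omega_p-\xi\|_\rho^2 .
\]
So by \eqref{eq:mean} the vector $p'=(\Ds(\rho)p-E_\rho\jj(\xi))/(1-\rho)$ satisfies $|p'|\le C\delta'|p|/\delta$. It is linear in $p$, and it is smooth in $\rho$ by Theorem \ref{thm:LOV}.

Replace $\xi$ by $\vartheta(\xi+\xi^0_{p'})$ and $\chi$ by $\vartheta\chi$. Then \eqref{eq:c3} holds, and so does \eqref{eq:c1} if $\delta'$ is small. For \eqref{eq:c2}, use also the last bound in \eqref{eq:coef} where $\vartheta\neq1$.
\end{proof}

\section{Local equilibrium along the Nash dynamics}\label{sec:local}

Fix a smooth even probability density $K$, supported in the unit ball and positive for $|x|\le1/2$. For $\e<1/4$ let $K_\e=\e^{-d}K(\cdot/\e)$. For a function $h$ on $\T_n$, put $h^\e(y)=n^{-d}\sum_{y'}K_\e(y-y')h(y')$. We set
\[
\rho_j=\eta^\e(x_j),\qquad \kappa_{ij}=\frac{n^{-d}K_\e(x_i-x_j)}{\rho_j},\qquad (\Pi Y)^i=\sum_j\kappa_{ij}Y^j,
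\]
where $(Y^j)$ is any family of functions or fields. Note that $\sum_i\kappa_{ij}=1$. The density $\eta^\e$ may exceed $1$ by $o(1)$, which is harmless once functions of the density are extended continuously. We have
\begin{equation}\label{eq:cover}
n^{-d}\sum_j\frac{K_\e(y-x_j)}{\rho_j}\le C\quad\text{for all }y,\qquad\text{hence}\qquad \sum_j\kappa_{ij}\le C,\qquad\sum_j\frac1{\rho_j}\le Cn^d .
\end{equation}
To see this, cover the ball of radius $\e$ around $y$ by $C$ balls of radius $\e/4$. If one of them contains $k$ players, each of these has $\rho_j\ge k(n\e)^{-d}/C$. The last inequality follows by integrating in $y$.

A \emph{colouring} is a family $\sigma_i(t)=s_i\one_{[0,t_i]}(t)$, with $s_i\in[-1,1]$ and $t_i\in[0,T]$. We set $\sigma(y)=\sigma_i(t)$ if $y=x_i$, and $\sigma(y)=0$ if $y$ is vacant. Colourings enter through the identity
\begin{equation}\label{eq:dual}
\sum_i\sup_{t\le T}\Big|\int_0^tr^i\,ds\Big|=\sup_\sigma\int_0^T\sum_i\sigma_ir^i\,dt .
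\end{equation}
A weight $G(y)=G(t,\x,\sigma,y)$ is \emph{$M$-slow} if $|G|\le M$, if a single move changes it by $o(1/n)$ uniformly, and if
\[
\sum_{y\in\T_n}|G(t,\x,\sigma,y)-G(t,\x,\sigma',y)|\le M\sum_i|\sigma_i(t)-\sigma_i'(t)| .
\]
A fixed smooth function of $(t,y,\eta^\e(y),\sigma^\e(y))$ is $M$-slow with $M$ independent of $\e$.

\begin{lemma}\label{lem:exchange}
Let $\psi(y)$ be a fixed polynomial in finitely many variables $\eta(y+z/n)$ and $\sigma(y+z/n)$. Let $y_0=y+z_0/n$ with $z_0\in\Z^d_*$ fixed. Let $W$ have one of the following forms:
\begin{itemize}
\item[(a)] $W(y)=\psi(y)\,(\eta(y_0)-\eta^\e(y))$, where $\psi$ involves neither $\eta(y_0)$ nor any colour other than $\sigma(y)$;
\item[(b)] $W(y)=\psi(y)\,(1-\eta(y_0))\,(h(y)-h^\e(y))$, where $h\in\{\eta,\sigma\}$ and $\psi$ involves neither $\eta(y)$ nor $\sigma(y)$.
\end{itemize}
Then, for every $M$-slow weight $G$,
\[
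\limsup_{n\to\infty}\E\sup_\sigma\Big|\int_0^Tn^{-d}\sum_yG(y)W(y)\,dt\Big|\le C'\e|\log\e|,
\]
where $C'$ depends only on $M$, $\psi$, $z_0$, $d$ and $R$.
\end{lemma}

\begin{proof}
For a bond $b$ of $\T_n$, let $\mathsf T_b$ exchange the contents of its ends if one of them is vacant, and do nothing otherwise. This is an involution of $\Omega_n$. Expand the mollified term in $W$ as an average over sites $y'$ with $|y'-y|\le\e$. We may discard the $y'$ in a fixed large lattice cube $Q$ centred at $y$, at a cost $o(1)$. For the other $y'$ we construct a product $\mathsf T$ of at most $C'\e n$ involutions $\mathsf T_b$, in a way that commutes with translations of $(y,y')$.

In case (a), take a path from $y_0$ to $y'$ that avoids $y$, with bonds $b_1,\dots,b_k$. Put $\mathsf T=\mathsf T_{b_1}\cdots\mathsf T_{b_k}\cdots\mathsf T_{b_1}$. It transposes $\eta(y_0)$ and $\eta(y')$, and it preserves the other occupation variables and the content of $y$.

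In case (b), suppose that $y_0$ is vacant, and fix a site $y''$ well inside $Q$, away from $y$, $y_0$ and the sites in $\psi$. By sliding the vacancy, we can bring the content of $y'$ into $Q$ and return the vacancy to $Q$, in $C'\e n$ steps and without touching $y$ or $y''$. Indeed, as $d\ge2$, the vacancy can go round that content and advance it by one site in a bounded number of slides. Inside $Q$, every even permutation of the other sites can be realized by sliding the vacancy along a closed path \cite{Wil}. We permute cyclically the contents that came from $y$, $y'$ and $y''$, and then undo the first stage. Each slide is some $\mathsf T_b$, and the sequence of bonds does not depend on the configuration. The resulting bijection $\mathsf T$ preserves the event $\{\eta(y_0)=0\}$. On this event it sends the content of $y$ to $y'$, and changes nothing outside $\{y,y',y''\}$.

Let $V=n^{-d}\sum_yG(y)W(y)$. Let $\langle\cdot\rangle$ be the uniform average on $\Omega_n$, and let $\langle\phi^2\rangle=1$. In the term that contains the variable at $y'$, change variables by $\mathsf T$. This changes $G$ by $o(1)$. So the contribution of $(y,y')$ to $\langle G(y)W(y)\phi^2\rangle$ is bounded in absolute value by
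\[
C'\langle|\phi^2\circ\mathsf T-\phi^2|\rangle+o(1)\le C'\sum_{b\text{ in }\mathsf T}\langle(\phi\circ\mathsf T_b-\phi)^2\rangle^{1/2}+o(1).
\]
Now average over $y$ with $y'-y$ fixed. Since $\sum_b(\phi\circ\mathsf T_b-\phi)^2=n^{-2}|\nabla^n\phi|^2$, we obtain
\[
|\langle V\phi^2\rangle|\le C'\e\,\langle n^{-d}|\nabla^n\phi|^2\rangle^{1/2}+o(1).
\]
The Feynman--Kac inequality for reversible chains \cite[Appendix 1, Lemma 7.2]{KL} then gives, for each fixed $\sigma$,
\[
\log\E_{\rm eq}\exp\Big(\pm\frac{n^d}\e\int_0^TV\,dt\Big)\le\int_0^T\sup_{\langle\phi^2\rangle=1}\Big\{\pm\frac{n^d}\e\langle V\phi^2\rangle-\frac12\langle|\nabla^n\phi|^2\rangle\Big\}dt\le(C'+o(1))n^d .
\]

Rounding the $s_i$ and $t_i$ to a grid of mesh $\e$ changes $\int_0^TV\,dt$ by at most $C'\e$. It leaves at most $(C/\e)^{2N}$ colourings. Let $Z$ be the maximum of $|\int_0^TV\,dt|$ over these. By the entropy inequality and \eqref{eq:entropy},
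\[
\frac{n^d}\e\,\E Z\le H(\PP\,|\,\PP_{\rm eq})+\log\E_{\rm eq}\exp\big(n^dZ/\e\big)\le C'n^d|\log\e|
\]
for large $n$. This proves the lemma.
\end{proof}

Expand a local function $\phi$ in monomials, and replace their factors one at a time using case (a). For $k\in\{0,1,2\}$ and every $M$-slow $G$, this gives
\begin{equation}\label{eq:LE}
\limsup_{n\to\infty}\E\sup_\sigma\Big|\int_0^Tn^{-d}\sum_i\sigma_i^k\,G(x_i)\big(\phi(\tau_i\eta)-\bar\phi(\eta^\e(x_i))\big)dt\Big|\le C'\e|\log\e| .
\end{equation}

We measure a family of functions $r^i(t,\x)$, which may depend on $n$, $\e$ and $\delta$, by
\[
\sn{r^i}:=\Lim\ n^{-d}\sum_i\E\Big[1\wedge\sup_{t\le T}\Big|\int_0^tr^i\,ds\Big|^2\Big].
\]
Note that $\sn{r^i+\tilde r^i}\le2\sn{r^i}+2\sn{\tilde r^i}$. The next three subsections estimate this quantity for three kinds of terms.

\subsection{Bounded local terms}
Call $(r^i)$ \emph{regular} if, up to $o(1)$, it is a finite sum of terms of the form
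\begin{equation}\label{eq:regular}
G(t,x_i)\,\phi(\tau_i\eta)\qquad\text{or}\qquad n^{-d}\sum_j\mathsf k(x_i-x_j)\,G(t,x_j)\,\phi(\tau_j\eta).
\end{equation}
Here $\phi$ is local and $\mathsf k$ is smooth. The factor $G(t,y)$ is a continuous function of $(t,y,\eta^\e(y),\nabla\eta^\e(y))$, uniformly Lipschitz in the last two arguments on bounded sets. These objects may depend on $\delta$ and $\e$, but not on $n$.

The \emph{average} $\bar r(t,x)$ is obtained by replacing the terms \eqref{eq:regular} with $G\bar\phi(\mu)$ and $\mathsf k*(\mu G\bar\phi(\mu))$ respectively. In $G$, the function $\eta^\e$ is replaced with $\mu^\e=K_\e*\mu$.

\begin{lemma}\label{lem:avg}
Let $(r^i)$ be regular. Suppose that $\E\iint\mu\,|\bar r-\bar r_0|\,dx\,dt\to0$ as $\e\to0$ and then $\delta\to0$. Then
\[
\sn{r^i}\le CT\,\E\|\bar r_0\|^2_{L^2_{t,x}}.
\]
\end{lemma}

\begin{proof}
Fix $\delta$ and $\e$. We use \eqref{eq:dual}, and \eqref{eq:LE} at a second scale $\e'$, to replace each $\phi(\tau_j\eta)$ by $\bar\phi(\eta^{\e'}(x_j))$. For terms of the second form, the slow weight is $G(t,y)\,n^{-d}\sum_i\sigma_i\mathsf k(x_i-y)$. The error vanishes as $n\to\infty$ and then $\e'\to0$. What remains is a bounded continuous function of $(t,x_i,\pi^n_t)$.

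Let $\Upsilon(s)=\min\{Ts^2,|s|\}$. Splitting according to whether $|r|\le1/T$, we find
\[
1\wedge\Big(\int_0^T|r|\,dt\Big)^2\le2\int_0^T\Upsilon(r)\,dt .
\]
Sum over the players and let $n\to\infty$, using Lemma \ref{lem:tight}. Then let $\e'\to0$ by dominated convergence. We obtain the bound $C\,\E\iint\mu\,\Upsilon(\bar r)$. The claim follows because $\Upsilon$ is $2$-Lipschitz and $\Upsilon(s)\le Ts^2$.
\end{proof}

\subsection{A Bessel inequality}
For large $n$, a local flow $\beta$ and a player $i$ define an antisymmetric field $\beta^i$ on $\Omega_n$. Its value is $\beta_e(\tau_i\eta)$ on the move $(i,e)$. On a move of another player it is $\beta_b(\tau_i\eta)$, where $b$ is the bond crossed, as seen from $x_i$. Then
\[
\dv^n\beta^i=n(\dv\beta)(\tau_i\eta),\qquad \nabla^n[\chi(\tau_i\eta)]=n(\dd\chi)^i .
\]
For a local family $\beta=\sum_k(c_k(\rho)\cdot p)\beta_k$ and a given smooth function $\varphi_\delta(t,x)$, we put
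\begin{equation}\label{eq:lift}
\beta^i=\sum_k\Psi_k(x_i)\beta_k^i,\qquad \Psi_k(y)=c_k(\eta^\e(y))\cdot\nabla\varphi_\delta(t,y).
\end{equation}
The coefficients are evaluated before the move. For families of functions we use the same formula with $\beta^i_k=\beta_k(\tau_i\eta)$.

We say that fields $(Y^i)$ have \emph{Bessel constant} $\Gamma$ if the nonnegative random variable
\[
\mathsf R=\sup_\sigma\int_0^T\Big(\Big|\sum_i\sigma_iY^i\Big|^2-\Gamma\sum_i\sigma_i^2\Big)dt
\]
satisfies $\lim_{\e\to0}\limsup_{n\to\infty}n^{-d}\,\E\mathsf R=0$ for each $\delta$.

\begin{lemma}\label{lem:bessel}
\begin{itemize}
\item[(a)] Let $\beta$ be a local family of flows with $\|\beta(\rho,p)\|_\rho\le L|p|$ for $\rho\in[0,1]$. Put $Y^i=\beta^i-(\Pi\beta)^i$ if $\beta$ is interior, or $Y^i=\beta^i$ if $\beta$ has no environment part. Then $(Y^i)$ has Bessel constant $CL^2\|\nabla\varphi_\delta\|_\infty^2$.
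\item[(b)] If $(Y^i)$ has a Bessel constant $\Gamma$ independent of $\delta$, then
\[
\sn{\alpha\cdot Y^i}\le T\,\Gamma\ \Lim\ n^{-d}\,\E\int_0^T|\alpha|^2dt
\]
for every field $\alpha$ for which this limit is finite.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose first that $\beta$ is interior. With $\bar\sigma=\sigma^\e/\eta^\e$ we have $\bar\sigma(x_j)=\sum_i\kappa_{ij}\sigma_i$, so
\[
\sum_i\sigma_iY^i=\sum_j(\sigma_j-\bar\sigma(x_j))\beta^j .
\]
Expand the square. The off-diagonal terms involve two players, at sites $y$ and $y+z/n$ with $z\neq0$ bounded, and a nearby move. The target $y_0$ of this move is vacant, so each such term contains the factor
\[
(1-\eta(y_0))\big(\sigma(y)-\bar\sigma(y)\eta(y)\big)=(1-\eta(y_0))\big((\sigma-\sigma^\e)(y)-\bar\sigma(y)(\eta-\eta^\e)(y)\big).
\]
This factor vanishes if $y$ is vacant, so we may set $\eta(y)=1$ in the other factors. Since $\beta$ is interior, the products of the $\Psi_k$ with powers of $\bar\sigma$ are $M$-slow, with $M$ independent of $\e$. By Lemma \ref{lem:exchange}(b), the off-diagonal terms are negligible.

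In the diagonal terms we expand $(\sigma_j-\bar\sigma(x_j))^2$ and use \eqref{eq:LE}. This replaces $|\beta^j|^2$ by
\[
\|\beta(\rho_j,\nabla\varphi_\delta(t,x_j))\|^2_{\rho_j}\le L^2\|\nabla\varphi_\delta\|_\infty^2+o(1).
\]
It remains to note that $\sum_j\bar\sigma(x_j)^2\le\sum_{i,j}\kappa_{ij}\sigma_i^2\le C\sum_i\sigma_i^2$, by Jensen's inequality and \eqref{eq:cover}.

If $\beta$ has no environment part and $Y^i=\beta^i$, there are only diagonal terms, and \eqref{eq:LE} applies directly.

(b) Let $S_i=\sup_t|\int_0^t\alpha\cdot Y^i\,ds|$, $\Sigma=\sum_i(1\wedge S_i)S_i$ and $\mathsf A=\int_0^T|\alpha|^2dt$. There is a random colouring with $|s_i|=1\wedge S_i$ for which $\Sigma=\int_0^T\alpha\cdot\sum_i\sigma_iY^i\,dt$. Since $\sum_is_i^2\le\Sigma$, the Cauchy--Schwarz inequality gives $\Sigma^2\le\mathsf A(T\Gamma\Sigma+\mathsf R)$. Hence
\[
\sum_i1\wedge S_i^2\le\Sigma\le T\Gamma\mathsf A+\sqrt{\mathsf A\mathsf R}.
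\]
Taking expectations finishes the proof.
\end{proof}

\subsection{Terms in divergence form}

\begin{lemma}\label{lem:LZ}
Let $Y^i$ be antisymmetric fields, continuous in time, with $\sum_i|Y^i_{j,e}|=O(1)$. Let $\varsigma>0$ and suppose that
\[
\limsup_{n\to\infty}n^{-d}\,\E\sup_\sigma\int_0^T\Big|\sum_i\sigma_iY^i\Big|^2dt\le\varsigma^2.
\]
Then
\[
\limsup_{n\to\infty}n^{-d}\sum_i\E\sup_{t\le T}\Big|\int_0^t\dv^nY^i\,ds\Big|\le C\varsigma .
\]
\end{lemma}

\begin{proof}
As $\PP_{\rm eq}$ is reversible, the time reversal of $\PP$ also has relative entropy at most $Cn^d$. We apply Girsanov's theorem for laws of finite entropy \cite{Leo}. It shows that the reversed process has jump intensities $n^2\hat\lambda_{j,e}$ satisfying
\begin{equation}\label{eq:rev}
\E\int_0^Tn^2\sum_{j,e}\ell(\hat\lambda_{j,e})\,dt\le Cn^d .
\end{equation}
We index $\hat\lambda$ by the original time and put $\hat a=n(\hat\lambda-1)$.

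Consider the sum of $Y^i/n$ over the moves made during $[0,t]$. Its compensator is $\int_0^t(\dv^nY^i+a\cdot Y^i)\,ds$. By antisymmetry, the corresponding sum for the reversed path has the opposite sign. Adding the two decompositions, we get
\[
-2\int_0^t\dv^nY^i\,ds=\int_0^t(a+\hat a)\cdot Y^i\,ds+M^i_t+\hat M^i_T-\hat M^i_{(T-t)-},
\]
where $M^i$ and $\hat M^i$ are martingales for the forward and reversed filtrations. We estimate the terms with a hat. The others are treated in the same way.

Write $Y^\sigma=\sum_i\sigma_iY^i$. Apply $(\lambda-1)s\le\ell(\lambda)+\exp(s)-1-s$ with $s=Y^\sigma_{j,e}/(\varsigma n)$. For large $n$ this gives
\[
\hat a\cdot Y^\sigma\le\varsigma\,n^2\sum_{j,e}\ell(\hat\lambda_{j,e})+\varsigma^{-1}|Y^\sigma|^2 .
\]
By \eqref{eq:dual} and \eqref{eq:rev}, the drift terms contribute at most $C\varsigma n^d$.

Averaging the hypothesis over constant signs $\sigma_i=\pm1$ gives $\E\int_0^T\sum_i|Y^i|^2dt\le(\varsigma^2+o(1))n^d$. Since $\lambda\le2+C\ell(\lambda)$,
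\[
\sum_i\E|\hat M^i_T|^2=\E\int_0^T\sum_{j,e}\hat\lambda_{j,e}\sum_i|Y^i_{j,e}|^2dt\le(2\varsigma^2+o(1))n^d+O(n^{d-2}).
\]
The inequalities of Doob and Cauchy--Schwarz finish the proof.
\end{proof}

\section{The corrected test functions}\label{sec:test}

Let $\varphi\in C^{1,2}([0,T]\times\T^d)$, and write $\|\varphi\|$ for its norm in this space. Choose smooth functions $\varphi_\delta\to\varphi$ in $C^{1,2}$ with $\|\varphi_\delta\|\le2\|\varphi\|$. With $\chi$ from Proposition \ref{prop:corr} and the notation \eqref{eq:lift}, we define
\begin{equation}\label{eq:w}
w^i=\varphi_\delta(t,x_i)+\frac1n\big(\chi^i-(\Pi\chi)^i\big).
\end{equation}
The last term is subtracted so that Lemma \ref{lem:bessel} applies.

Let $q^i$ be the part of $\iota^i+(\dd\chi)^i$ carried by the moves of player $i$, \emph{always computed with $\varphi=u$}. Put $q=\sum_iq^i$ and $\alpha=a+q$. The errors in the control and in the density are
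\begin{equation}\label{eq:ED}
\cE=\Lim\ n^{-d}\,\E\int_0^T|\alpha|^2dt,\qquad \cD=\E\|\mu-m\|^2_{L^2_tH^1_x}.
\end{equation}
By \eqref{eq:c2} and Lemma \ref{lem:bessel}(a), $(q^i)$ has Bessel constant $C\Lambda^2$. Together with \eqref{eq:entropy} and \eqref{eq:mu}, this shows that $\cE$ and $\cD$ are finite.

\begin{theorem}\label{thm:test}
We have
\[
\sn{(\partial_t+L_a)w^i-(\partial_t+\cA)\varphi(t,x_i)}\le CT\|\varphi\|^2(\cE+\cD).
\]
\end{theorem}

\begin{proof}
\emph{The gradient of $w^i$.} Let $\Psi$ be one of the coefficients in \eqref{eq:lift} for an interior family. Put
\[
\Psi^{[i]}(y)=\frac{K_\e(x_i-y)\Psi(y)}{\eta^\e(y)},\qquad\text{so that}\qquad \kappa_{ij}\Psi(x_j)=n^{-d}\Psi^{[i]}(x_j).
\]
A move changes the function $\eta^\e$ by $O(n^{-d-1})$. Therefore
\begin{equation}\label{eq:incr}
\begin{aligned}
\nabla^n_{l,e}[\Psi(x_i)]&=\begin{cases}e\cdot\nabla\Psi(x_i)+O(1/n),&l=i,\\O(n^{-d}),&l\ne i,\end{cases}\\
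\nabla^n_{l,e}[\Psi^{[i]}(x_j)]&=\begin{cases}e\cdot\nabla\Psi^{[i]}(x_j)+O(1/n),&l=j\neq i,\\O(1),&l=i,\\O(n^{-d}),&l\ne i,j.\end{cases}
\end{aligned}
\end{equation}
Write $Y^i\simeq\tilde Y^i$ if the absolute differences sum to $O(1/n)$, both over the moves for fixed $i$ and over $i$ for a fixed move. By \eqref{eq:incr},
\begin{equation}\label{eq:grad}
\nabla^nw^i\simeq\iota^i+(\dd\chi)^i-(\Pi\,\dd\chi)^i .
\end{equation}
We have $\|\dd\chi(\rho,p)\|_\rho\le C|p|$ by \eqref{eq:c2}. So Lemma \ref{lem:bessel} shows that $(\nabla^nw^i)$ has Bessel constant $C\|\varphi\|^2$, and that
\begin{equation}\label{eq:t1}
\sn{\alpha\cdot\nabla^nw^i}\le CT\|\varphi\|^2\cE .
\end{equation}

\emph{The terms of order $n$.} The antisymmetric part of a field is $Y^{\rm as}_{j,e}(\x)=\frac12(Y_{j,e}(\x)-Y_{j,-e}(\x^{j,e}))$. If $Y$ is antisymmetric and $V$ is a function, then
\begin{equation}\label{eq:leibniz}
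(VY)^{\rm as}_{j,e}=\Big(V+\frac1{2n}\nabla^n_{j,e}V\Big)Y_{j,e},\qquad \dv^n(VY)^{\rm as}=V\dv^nY+\frac12\nabla^nV\cdot Y .
\end{equation}
Define
\[
B^i=\big(\xi^i-(\Pi\xi)^i+(\Pi(\vartheta\iota))^i\big)^{\rm as},\qquad Y^i=\nabla^nw^i-B^i .
\]
The fields $Y^i$ are antisymmetric. With the interior family $\zeta=\vartheta\iota+\dd\chi-\xi$, relations \eqref{eq:incr}, \eqref{eq:grad} and \eqref{eq:leibniz} give
\[
Y^i\simeq((1-\vartheta)\iota)^i+\zeta^i-(\Pi\zeta)^i .
\]
By \eqref{eq:c1}, the fields $\zeta^i-(\Pi\zeta)^i$ have Bessel constant $C\delta^2\|\varphi\|^2$. The fields $((1-\vartheta)\iota)^i$ have disjoint supports. By \eqref{eq:LE}, the sum of their squares can be replaced by
\[
2\sum_i(1-\vartheta(\rho_i))^2(1-\rho_i)|\nabla\varphi_\delta(t,x_i)|^2\le C\|\varphi\|^2\big(\delta n^d+\#\{i:\rho_i\le2\delta\}\big)\le C\|\varphi\|^2\delta n^d,
\]
where the last step uses \eqref{eq:cover}. For small $\e$, Lemma \ref{lem:LZ} therefore applies with $\varsigma=C\sqrt\delta\,(1+\|\varphi\|)$. Hence
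\begin{equation}\label{eq:t2}
\sn{\dv^nY^i}=0 .
\end{equation}

\emph{The bounded terms.} We have
\[
(\partial_t+L_a)w^i=\alpha\cdot\nabla^nw^i+\dv^nY^i+\big(\partial_tw^i+\dv^nB^i-q\cdot\nabla^nw^i\big).
\]
We claim that the last bracket is regular, and that its average tends to $(\partial_t+\cA[\mu])\varphi$ in the sense of Lemma \ref{lem:avg}. Clearly $\partial_tw^i=\partial_t\varphi_\delta(t,x_i)+O(1/n)$.

Let $\Psi_k$ be the coefficients of $\xi$, let $\jj_k=\jj(\xi_k)$, and put $\Theta=\vartheta(\eta^\e)\nabla\varphi_\delta$. We show that
\begin{equation}\label{eq:divB}
\dv^nB^i=\sum_k\nabla\Psi_k(x_i)\cdot\jj_k(\tau_i\eta)-n^{-d}\sum_{j,k}\nabla\Psi_k^{[i]}(x_j)\cdot\jj_k(\tau_j\eta)+n^{-d}\sum_j\nabla\cdot\Theta^{[i]}(x_j)+o(1).
\end{equation}
The first two terms follow from \eqref{eq:leibniz}, \eqref{eq:incr} and $\dv\xi_k=0$. Here we use that only $O(1)$ of the fields $\xi_k^j$ are nonzero on a given move. The contribution of $\Pi(\vartheta\iota)$ is, up to $o(1)$,
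\[
n^{1-d}\sum_{y\in\T_n}\sum_e\eta(y)\big(1-\eta(y+e/n)\big)\,\tfrac12\big(\Theta^{[i]}(y)+\Theta^{[i]}(y+e/n)\big)\cdot e .
\]
The part that is quadratic in $\eta$ cancels under $(y,e)\mapsto(y+e/n,-e)$. A Taylor expansion of the linear part gives the third term of \eqref{eq:divB}.

Thus $\dv^nB^i$ is regular. Since $\mu\in L^2_tH^1_x$, we may integrate by parts in its average, which becomes
\[
\sum_k\nabla\Psi_k\cdot\bar\jj_k(\mu)+K_\e*\Big[\frac1{\mu^\e}\Big(\sum_k\Psi_k\,\nabla\cdot\big(\mu\,\bar\jj_k(\mu)\big)-\Theta\cdot\nabla\mu\Big)\Big].
\]
Here $\Psi_k$ and $\Theta$ are computed from $\mu^\e$, and they vanish where $\mu^\e\le\delta$. As $\e\to0$, we have $\mu^\e\to\mu$ in mean square in $L^2_tH^1_x$. By \eqref{eq:c3}, the average therefore converges in mean in $L^1_{t,x}$ to
\[
\frac1\mu\Big(\nabla\cdot\big(\mu\,\vartheta(\mu)\Ds(\mu)\nabla\varphi_\delta\big)-\vartheta(\mu)\nabla\mu\cdot\nabla\varphi_\delta\Big).
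\]
Multiply by $\mu$ and let $\delta\to0$. Since $\Ds(\rho)\le1-\rho$, the function $\rho\Ds(\rho)\vartheta'(\rho)$ is bounded uniformly in $\delta$, and it tends to zero pointwise. Moreover, both $\nabla\mu$ and $\mu\Ds(\mu)$ vanish almost everywhere on $\{\mu\in\{0,1\}\}$. By dominated convergence, the limit is $\mu\,(\Ds(\mu)\Delta\varphi+\Xi(\mu)\nabla\mu\cdot\nabla\varphi)$.

Next, \eqref{eq:grad} gives
\[
q\cdot\nabla^nw^i=q^i\cdot\iota^i+\phi^i-(\Pi\phi)^i+o(1),\qquad \phi^j=q\cdot(\dd\chi)^j .
\]
Only players within $O(1/n)$ of $x_j$ contribute to $\phi^j$, so their coefficients may be frozen at $x_j$. All these terms are then regular. The average $\Phi_\e$ of $(\phi^i)$ is bounded uniformly in $\e$, vanishes where $\mu^\e\le\delta$, and converges almost everywhere as $\e\to0$. The average of $\phi^i-(\Pi\phi)^i$ is $\Phi_\e-K_\e*(\mu\Phi_\e/\mu^\e)$, so it tends to zero in $L^1$. By \eqref{eq:c2} and \eqref{eq:mean}, the average of $q^i\cdot\iota^i$ tends to $2\Ds(\mu)\nabla u\cdot\nabla\varphi$. This proves the claim.

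Finally, Theorem \ref{thm:LOV} and \eqref{eq:bounds} give
\[
|\cA[\mu]\varphi-\cA[m]\varphi|\le C\|\varphi\|\big(|\mu-m|+|\nabla\mu-\nabla m|\big).
\]
The theorem now follows from Lemma \ref{lem:avg}, \eqref{eq:t1} and \eqref{eq:t2}.
\end{proof}

\section{Convergence of the Nash system}\label{sec:conv}

We first control the density by the strategies.

\begin{lemma}\label{lem:density}
We have $\cD\le C\cE$.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth vector field. By \eqref{eq:LE}, \eqref{eq:c2} and \eqref{eq:mean},
\[
\Lim\ \E\Big|\langle J[q],\psi\rangle-\int_0^T\big\langle\pi^n_t,\,2\Ds(\eta^\e)\nabla u\cdot\psi\big\rangle dt\Big|=0 .
\]
Put $\tilde J=J+2\mu\Ds(\mu)\nabla u$. Apply \eqref{eq:young} to $Y=\alpha=a+q$, and take the maximum over a finite set of $\psi$ containing $0$. Passing to the limit, we get $\E\max_\psi(\langle\tilde J,\psi\rangle-\|\psi\|_{L^2}^2)\le C\cE$. As in Lemma \ref{lem:tight}, this implies $\E\|\tilde J\|^2_{L^2}\le C\cE$. By \eqref{eq:mfg} and \eqref{eq:mu},
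\[
(\partial_t-\Delta)(\mu-m)=\nabla\cdot\Big(2\big(\mu\Ds(\mu)-m\Ds(m)\big)\nabla u-\tilde J\Big),\qquad(\mu-m)(0)=0 .
\]
The energy estimate and Gr\"onwall's lemma give $\|\mu-m\|^2_{L^2_tH^1_x}\le C\|\tilde J\|_{L^2}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf The equation for the difference.} Let $w^i$ be given by \eqref{eq:w} with $\varphi=u$. Define
\[
\bar\lambda_{i,e}=\exp\big(-n^{-1}\nabla^n_{i,e}w^i\big),\qquad \tilde\cL^i=n^2\sum_e\bar\lambda_{i,e}\,\ell\big(\lambda_{i,e}/\bar\lambda_{i,e}\big).
\]
By \eqref{eq:grad}, $\nabla^n_{i,e}w^i=q_{i,e}+O(1/n)$. Since $\lambda$ is bounded above and below,
\begin{equation}\label{eq:coercive}
|\alpha_i|^2\le C\tilde\cL^i+o(1).
\end{equation}
A direct computation gives
\[
\cL^i-\tilde\cL^i=n^2\sum_e\big((\lambda_{i,e}-1)\log\bar\lambda_{i,e}+1-\bar\lambda_{i,e}+\log\bar\lambda_{i,e}\big)=\frac12|q^i|^2-\alpha\cdot q^i+O\Big(\frac{1+|a_i|}n\Big).
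\]
Put $r^i=(\partial_t+L_a)w^i+f^i+\cL^i-\tilde\cL^i$. The Nash system yields the exact identity
\begin{equation}\label{eq:diff}
(\partial_t+L_a)(v^i-w^i)=-\tilde\cL^i-r^i .
\end{equation}
By \eqref{eq:short}, and up to an error $O((1+|a_i|)/n)$, $r^i$ is the sum of the three terms
\[
(\partial_t+L_a)w^i-(\partial_t+\cA)u(t,x_i),\qquad-\alpha\cdot q^i,\qquad f^i+\tfrac12|q^i|^2-\big(F(\cdot,m)+\Do(m)|\nabla u|^2\big)(t,x_i).
\]
The first is estimated by Theorem \ref{thm:test} and the second by Lemma \ref{lem:bessel}(b). The third is regular, and by \eqref{eq:c2} its average tends to
\[
F(x,\mu)-F(x,m)+\big(\Do(\mu)-\Do(m)\big)|\nabla u|^2 .
\]
The function $\Do$ is bounded and locally Lipschitz, and $m$ stays in a compact subset of $(0,1)$. So this expression is bounded by $C\Lambda|\mu-m|$. Lemmas \ref{lem:avg} and \ref{lem:density} now give
\begin{equation}\label{eq:rsmall}
\sn{r^i}\le CT\Lambda^2(\cE+\cD)\le CT\Lambda^2\cE .
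\end{equation}

\medskip
{\bf Stability.} Let
\[
A^i_t=\int_0^tr^i\,ds,\qquad Z^i_t=(v^i-w^i)(t,X_t)+A^i_t,\qquad \theta_i=T\wedge\inf\{t:|A_t^i|\ge1\}.
\]
By \eqref{eq:diff}, $Z^i$ has drift $-\tilde\cL^i$. Its jump under the move $(j,e)$ is $z_{j,e}=n^{-1}\nabla^n_{j,e}(v^i-w^i)$. With $\Phi(z)=\exp(z)-1-z\ge0$, the drift of $\Phi(Z^i)$ is therefore
\[
\tilde\cL^i+\exp(Z^i)\Big(n^2\sum_{j,e}\lambda_{j,e}\Phi(z_{j,e})-\tilde\cL^i\Big).
\]
For the moves of player $i$ we have $\lambda_{i,e}=\bar\lambda_{i,e}\exp(-z_{i,e})$. Since $\exp(-z)\Phi(z)=\ell(\exp(-z))$, the terms with $j=i$ in the sum add up to exactly $\tilde\cL^i$. Hence the drift of $\Phi(Z^i)$ is at least $\tilde\cL^i$, and
\[
\E\,\Phi(Z^i_0)+\E\int_0^{\theta_i}\tilde\cL^i\,dt\le\E\,\Phi(Z^i_{\theta_i}).
\]
For large $n$ we have $|Z^i|\le C$ on $[0,\theta_i]$, so $\Phi(Z^i)$ is comparable to $|Z^i|^2$ there. If $\theta_i<T$, then $\sup_t|A_t^i|\ge1$. If $\theta_i=T$, then $|Z^i_T|\le|A^i_T|+\|\varphi_\delta-u\|_\infty+o(1)$. Using \eqref{eq:coercive}, we obtain
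\[
\Lim\ n^{-d}\sum_i\E\Big[|Z^i_0|^2+\int_0^{\theta_i}|\alpha_i|^2dt\Big]\le C\sn{r^i}.
\]
After $\theta_i$ we use $|\alpha_i|^2\le2|a_i|^2+2|q^i|^2$. We bound the first term by \eqref{eq:entropy}. For the second we use the Bessel inequality for $(q^i)$, with the colouring $\sigma_i\equiv\one_{\{\theta_i<T\}}$. This gives
\[
\Lim\ n^{-d}\sum_i\E\int_{\theta_i}^T|\alpha_i|^2dt\le C\,\Lim\ n^{-d}\sum_i\PP(\theta_i<T)\le C\sn{r^i}.
\]
Combining these bounds with \eqref{eq:rsmall}, we arrive at
\[
\cE+\limsup_{n\to\infty}n^{-d}\sum_i|v^i(0,\x^n)-u(0,x_i^n)|^2\le CT\Lambda^2\cE\le CRc_*\,\cE .
\]
Choose $c_*$ so that $CRc_*<1$. As $\cE$ is finite, $\cE=0$. This proves (i), because $Nn^{-d}\to\int m_0>0$. By Lemma \ref{lem:density}, $\mu=m$ almost surely. So $\pi^n$ converges in law to a deterministic continuous path, which proves (ii).

\medskip
{\bf Trajectories.} Because the labels are random, $X^1$ is the trajectory of a uniformly chosen player. Let $\varphi\in C^\infty(\T^d)$, take $\varphi_\delta=\varphi$, and let $M$ be the Dynkin martingale of the corresponding $w^1$. Put
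\[
M^\varphi_t=\varphi(X^1_t)-\varphi(X^1_0)-\int_0^t\cA\varphi(s,X^1_s)\,ds .
\]
Since $\cE=\cD=0$, Theorem \ref{thm:test} and exchangeability give $\Lim\,\E[1\wedge\sup_t|M_t-M^\varphi_t|^2]=0$.

For fixed $\delta$ and $\e$, the jumps of $M$ are $O(1/n)$ and its bracket is Lipschitz in time, uniformly in $n$. So $M$ is tight with continuous limits. By approximation the same holds for $\varphi(X^1)$, and hence for $X^1$.

Averaging the Bessel inequality for $(\nabla^nw^i)$ over signs gives $\Lim\,\E M_T^2\le C\|\varphi\|^2$. As $M^\varphi$ is bounded, it follows that $\Lim\,\E\sup_t|M_t-M^\varphi_t|=0$. Every limit law of $X^1$ therefore solves the martingale problem for $\cA$, with initial density $m_0/\int m_0$. The coefficients of $\cA$ are continuous and uniformly elliptic, so this problem has a unique solution \cite{SV}. This proves (iii).
\end{proof}

\appendix

\section{Solvability of the limit system}\label{app}

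\begin{proof}[Proof of Proposition \ref{prop:mfg}]
Let $\bar m$ solve the heat equation with initial datum $m_0$. It takes values in $[2\varkappa,1-2\varkappa]$ for some $\varkappa>0$. Fix $r>2(d+2)$. The parabolic Sobolev space $W=W^{1,2}_r$ embeds compactly in the parabolic H\"older space $\mathcal B=C^{3/4,3/2}$. For functions that vanish at one end of $[0,T]$, the embedding constant and the constants in the linear estimates of \cite[Chapter IV]{LSU} are uniform in $T\le R$.

Let $\mathcal C$ be the closed convex set of pairs $(\tilde u,\tilde m)$ with $\|\tilde u\|_{\mathcal B}\le L\Lambda$ and $\|\tilde m-\bar m\|_{\mathcal B}\le\varkappa$, where $L$ will be chosen below. Given such a pair, solve successively the linear problems
\begin{align*}
-\partial_tu-\Ds(\tilde m)\Delta u-\Xi(\tilde m)\nabla\tilde m\cdot\nabla u&=F(x,\tilde m)-(2\Ds-\Do)(\tilde m)|\nabla\tilde u|^2,&u(T)&=g,\\
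\partial_tm-\Delta m&=2\,\nabla\cdot\big(\tilde m\Ds(\tilde m)\nabla u\big),&m(0)&=m_0 .
\end{align*}
By Theorem \ref{thm:LOV} and Proposition \ref{prop:coef}, the first operator is uniformly parabolic, with uniformly H\"older continuous coefficients. Hence
\[
\|u-g\|_W\le CT^{1/r}(\Lambda+L^2\Lambda^2),\qquad \|u\|_{\mathcal B}\le C_1\Lambda\big(1+L^2T^{1/r}\Lambda\big),
\]
with constants independent of $L$. Take $L=2C_1$. Note that $T^{1/r}\Lambda\le c_*^{1/r}R^{1-1/r}$. For small $c_*$ we therefore have $\|u\|_{\mathcal B}\le L\Lambda$ and $\|\nabla u\|_{L^r}+\|D^2u\|_{L^r}\le CT^{1/r}\Lambda$. The second equation then gives $\|m-\bar m\|_W\le CT^{1/r}\Lambda$. After decreasing $c_*$, we conclude that $(u,m)\in\mathcal C$.

The map $(\tilde u,\tilde m)\mapsto(u,m)$ is continuous by the linear estimates, and it is compact. By Schauder's theorem it has a fixed point, which solves \eqref{eq:mfg} and satisfies $\varkappa\le m\le1-\varkappa$. Since $\Do$ is locally Lipschitz, the right-hand side of the first equation has $C^{1/4,1/2}$ norm at most $C\Lambda$. The Schauder estimates give $\|u\|_{C^{5/4,5/2}}\le C\Lambda$, and then $\|m\|_{C^{5/4,5/2}}\le C$. This proves \eqref{eq:bounds}.
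\end{proof}

\end{document}
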